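\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rk}{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\E{\mathcal{E}}
\newcommand\U{\mathcal{U}}
\newcommand\op[1]{\mathop{\rm #1}\nolimits}
\newcommand\ot{\otimes}
\newcommand\p{\partial}
\newcommand\z{\sigma}

\begin{document}

\title{The h-principle for elliptic field equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the parametric h-principle, on all compact manifolds with boundary, for generic solutions of natural elliptic systems whose compatibility conditions are identities of Bianchi type. In particular, in dimension at least four the Einstein metrics without local Killing fields form a weakly contractible space. The Einstein--Yang--Mills, prescribed Ricci, anti-self-duality and minimal submanifold equations are covered as well.
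\end{abstract}

\maketitle

\section*{Introduction}

Involutivity of the Einstein equations goes back to E.~Cartan; see \cite{Ga,DT} for later treatments. B.~Kruglikov \cite{Kr} derived it from the Spencer cohomology. Only three groups are non-zero, and they account for the unknowns, the equations and the Bianchi identity. The Cartan--K\"ahler theorem then describes the solutions near a point. It does not say what space the solutions on a given manifold form.

For differential inequalities on open manifolds this question is answered by M.~Gromov's h-principle \cite{Gr,EM}: genuine and formal solutions have the same homotopy type. His theorem extends to equations whose solutions can be deformed locally (microflexible equations). Elliptic field equations are not of this kind, because their solutions obey unique continuation. Flexible methods have therefore given pinched metrics \cite{St} and metrics of negative Ricci curvature \cite{Lo}, rather than Einstein metrics.

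For the Einstein equation on a compact manifold with boundary, M.~Anderson \cite{An} proved that the moduli space, if non-empty, is a Banach manifold when $\pi_1(M,\p M)=0$. This is a local statement about that space. In Lorentzian signature there is no restriction on the topology of a Cauchy surface \cite{IMP}. The parametric h-principles for rigid equations known to us come from complex analysis, as for non-flat conformal minimal surfaces in Euclidean space \cite{FL}.

In this paper we show that the cohomological structure found in \cite{Kr} governs the global problem too. For a natural elliptic system with that structure, the space of generic solutions on a compact manifold with boundary is weakly homotopy equivalent to the space of generic formal solutions (Theorem \ref{main}). For the Einstein equation, generic means without local Killing fields, and the space turns out to be weakly contractible (Theorem \ref{einstein}). For systems without identities every solution is generic.

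The proof has three parts. Along a hypersurface the system reduces to constraints, which can be deformed locally when there are no symmetries. This is the mechanism of \cite{Mo,CS}, and we combine it with Gromov's form of the Nash implicit function theorem. Next we turn a solution along a hypersurface into a solution in a neighbourhood, by splitting the error into two conserved sources and moving them apart. This step replaces microflexibility and is the main new one. It draws on DeTurck's idea of displacing the source \cite{DT} and on solution operators with prescribed support \cite{CM,MOT}. Finally we use the zigzag construction of \cite{Gr,EM}, with the interpolation confined to hypersurfaces.

\section{Background: jets, identities and formal solutions}\label{S1}

Throughout, $M$ is a compact connected manifold of dimension $n\ge2$ with non-empty boundary, $T=TM$, and all data are $C^\infty$. A section is \emph{flat} on a set if it vanishes there to infinite order.

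Let $\pi$ be a fibre bundle over $M$ with vertical tangent bundle $N$, and let $\U\subset J^{k-1}\pi$ be open. We consider only sections $u$ whose $(k-1)$-jets lie in $\U$. Let $V$ be a vector bundle over $\U$, with pull-back $V_u$ to $M$, and let $W$ be a vector bundle over $M$, possibly zero. We study an equation with an identity:
\begin{equation}\label{sys}
E(u)=0,\qquad B_uE(u)\equiv0 .
\end{equation}
Here $E(u)\in\Gamma(V_u)$ is an operator of order $k$ which is affine in the derivatives of order $k$. The operator $B_u:\Gamma(V_u)\to\Gamma(W)$ is linear of first order; its coefficients depend on $j^ku$, and its symbol only on $j^{k-1}u$. We call (\ref{sys}) a \emph{natural elliptic system} if the following hold.
\begin{itemize}
\item[(E)] For real $\xi\ne0$ the symbol sequence $N\xrightarrow{\z_E(\xi)}V\xrightarrow{\z_B(\xi)}W\to0$ is exact.
\item[(F)] The map $\z_B(\xi)$ is onto for all complex $\xi\ne0$, i.e.\ the adjoint $B_u^*$ has finite type.
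\item[(N)] Isotopies of embeddings in $M$, starting at the inclusion, lift to the bundles so as to preserve $\U$, $E$ and $B$.
\end{itemize}
Condition (N) holds for tensor fields, for maps to a fixed manifold and for connections on a principal bundle.

We fix auxiliary metrics and connections. For a small vertical field $h$ we write $u+h$ for the displacement of $u$ by the fibrewise exponential map, and identify $V_{u+h}$ with $V_u$ by parallel transport. The linearization of $E$ at $u$ is denoted by $L$, and that of $u\mapsto B_u$ by $B'$. By (\ref{sys}),
\begin{equation}\label{BL}
B_uLh=-(B'h)E(u).
\end{equation}

Let $\E_l\subset J^l\pi$, $k\le l\le\infty$, be the prolongations of the equation.

\begin{prop}\label{inv}
The projections $\E_k\to\U$ and $\E_{l+1}\to\E_l$ are affine bundles.
\end{prop}

\begin{proof}
Let $v(\xi)$ be a homogeneous $V^*$-valued polynomial with $\z_E(\xi)^tv=0$. By (E) it lies in the image of $\z_B(\xi)^t$ for real $\xi\neq0$. By (F) these images form a holomorphic subbundle over $\C^n\setminus0$. Hence $v=\z_B^tY$ with $Y$ holomorphic and homogeneous there, and $Y$ is a polynomial by Hartogs' theorem. Dually, the sequences
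\begin{equation}\label{res}
S^{m+k}T^*\ot N\to S^mT^*\ot V\to S^{m-1}T^*\ot W\to0,\qquad m\ge0,
\end{equation}
are exact. If $E(u)=O(|x|^m)$, then (\ref{sys}) puts its leading term in the kernel of the second map. So this term can be removed by changing the derivatives of order $m+k$. The possible choices form an affine space of constant dimension.
\end{proof}

As in \cite{Kr}, the resolution (\ref{res}) shows that the system is involutive, with Spencer cohomology $H^{0,0}=N$, $H^{k-1,1}=V$, $H^{k-1,2}=W$ only.

Call an infinite jet of $u$ \emph{generic} if $B_u^*Y=0$ has no non-zero formal solution at its base point. By Lemma \ref{fin} of the Appendix this is an open condition, detected at a finite order on compact sets. A section is generic if all its jets are. Let $\E^*\subset\E_\infty$ be the set of generic jets. Continuous sections of $\E^*$ are called \emph{generic formal solutions}, and those of the form $j^\infty u$ are called \emph{holonomic}.

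\begin{theorem}\label{main}
For a natural elliptic system on $M$, the map $u\mapsto j^\infty u$ is a weak homotopy equivalence from the space of generic solutions, with the $C^\infty$ topology, to the space of generic formal solutions. If all jets are generic, for instance if $W=0$, then $u\mapsto j^{k-1}u$ is a weak homotopy equivalence from the space of all solutions to the space of continuous sections of $\U$.
\end{theorem}

The second claim follows from the first and Proposition \ref{inv}. The first is proved in Section \ref{S4}.

Below, $Z$ is a closed ball of any dimension. A \emph{family near} a compact set is a continuous family, indexed by $z\in Z$, defined on one neighbourhood of that set. We say that the h-principle \emph{holds near} $K\subset\op{int}M$ if every family of generic formal solutions near $K$, holonomic for $z\in\p Z$, can be deformed to a holonomic family while staying holonomic for $z\in\p Z$. Using a collar of $\p Z$, one can then make the deformation constant on $\p Z$.

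\begin{rk}\label{close}
Let $\theta_z$ be a family of generic formal solutions near a compact set $A$. There are $l$ and $\epsilon$ such that any family of formal solutions whose $l$-jets on $A$ are $\epsilon$-close to those of $\theta_z$ is generic and homotopic to $\theta_z$ near $A$. The homotopy can be taken constant for those $z$ where the families agree. Indeed, genericity is detected on an open subset of the manifold $\E_l$, and the higher jets lie in affine bundles.
\end{rk}

\section{Solutions along a hypersurface}\label{S2}

Let $\Sigma=\{t=0\}$ be a hypersurface. Since $\z_B(dt)\z_E(dt)=0$, the \emph{constraint operator}
$$
C(u)=\z_B(dt)E(u)|_\Sigma
$$
is a differential operator on $\Sigma$ in the Cauchy data $\p_t^iu|_\Sigma$, $i<k$. The next lemma is proved in the Appendix.

\begin{lem}\label{kid}
Near any compact set of jets from $\E^*$ over $\Sigma$, the linearization $C'$ has a differential right inverse whose coefficients are smooth functions of a finite jet of the Cauchy data.
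\end{lem}

Thus $C$ is infinitesimally invertible on an open set $\mathcal O$ of jets of Cauchy data. We use the Nash--Gromov implicit function theorem \cite[2.3.2]{Gr} in the following form.

\smallskip

{\it Fix a compact family of data with jets in $\mathcal O$, a compact set $D\subset\Sigma$ and $\delta>0$. For all smooth data $w$ close to the family, and all smooth $f$ supported in $D$ and close to zero, there are smooth data $w_f$ with $C(w_f)=C(w)+f$. They depend continuously on $(w,f)$, satisfy $w_0=w$, and equal $w$ outside the $\delta$-neighbourhood of $\op{supp}f$.}

\smallskip

New Cauchy data are realized by adding to $u$ a polynomial in $t$ of degree less than $k$.

\begin{lem}\label{CK}
{\rm(a)} If $C(u)=0$, there is $h=O(t^k)$ such that $E(u+h)$ is flat on $\Sigma$. The Taylor series of $h$ at $x\in\Sigma$ depends continuously on that of $u$, and is zero if $E(u)$ is flat at $x$. One can choose $h$ continuously in compact families, with $h=0$ over every open subset of $\Sigma$ on which $E(u)$ is flat.

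{\rm(b)} Let $u$ be generic with $E(u)$ flat on $\Sigma$, and let $f$ be compactly supported with $B_uf=0$. Then $f-Lh$ is flat on $\Sigma$ for some $h$ supported in any given neighbourhood of $\Sigma\cap\op{supp}f$.
\end{lem}

\begin{proof}
Suppose $E(u)=t^me+O(t^{m+1})$. Then $\z_B(dt)e=0$: for $m=0$ this is the constraint, and for $m>0$ it follows from (\ref{sys}). By (E) we can remove $e$ by adding $t^{m+k}\eta$ to $u$, where $\eta$ is obtained from $e$ by the pseudo-inverse of $\z_E(dt)$. Iterating and summing by Borel's lemma gives (a).

For (b), first solve $C'h=\z_B(dt)f|_\Sigma$ by Lemma \ref{kid}. By (\ref{BL}), $B_u(f-Lh)$ is flat on $\Sigma$, so the same recursion applies. All the steps are local on $\Sigma$.
\end{proof}

\section{From a hypersurface to its neighbourhood}\label{S3}

The series of Lemma \ref{CK} need not converge. We now show that, after a small global correction, it can be replaced by a true solution.

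\begin{prop}\label{real}
Let $A\subset\op{int}M$ be compact and nowhere dense. Let $\Sigma\subset\op{int}M$ be a compact hypersurface, possibly disconnected and with corners, which has a product thickening $\Sigma\times[-2\tau,2\tau]$ meeting $A$ only in $\Sigma$. Let $u_z$ be a family of generic sections near $A\cup\Sigma$ such that $E(u_z)$ is flat on $\Sigma$ and vanishes on a fixed neighbourhood of $A\setminus\op{int}\Sigma$.

Then for any $l$ and $\epsilon$ there is a family of generic solutions $\tilde u_z$ near $A$ whose $l$-jets on $A$ are $\epsilon$-close to those of $u_z$. If $E(u_z)\equiv0$, then $\tilde u_z=u_z$.
\end{prop}

\begin{proof}
As $Z$ is contractible, we identify the bundles for different $z$ and drop $z$ from the notation. Write $B=B_u$ and $\rho=E(u)$, and call $f$ \emph{closed} if $Bf=0$.

After decreasing $\tau$, choose compact smooth domains $\Omega\subset\op{int}\Omega^+$ such that $u$ is defined and generic on $\Omega^+$, and $\op{int}\Omega$ contains $A$ and $\Sigma\times[-2\tau,2\tau]$. Let $U$ be a small open neighbourhood of $A$ with smooth boundary, to be chosen later. Put
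$$
Q_+=\Sigma\times[0,\tau],\qquad Q_-=\Sigma\times[-\tau,0],\qquad Q_\infty=\Omega\setminus U .
$$
Let $H^m_Q$ be the space of sections in the Sobolev space $H^m(\Omega)$ that are supported in $Q$.

\smallskip

{\it Step 1: right inverses of $B$.} By Lemma \ref{fin} there is $q$ such that $j^{q+1}Y$ is a linear function of $j^q(B^*Y)$. Taking adjoints, we get a differential operator $R$ with $BR=1$. In each chart we also get differential operators $R_\alpha$ of order at most $q$ with $BR_\alpha=\p^\alpha$, for $|\alpha|\le q+1$. The differential operator $p=1-RB$ is a projection onto the closed sections.

On a Lipschitz domain, Bogovskii's operator \cite{CM} writes any $f\in H^m_0$ as $f_0+\op{div}f_1$ with $f_0,f_1\in H^{m+1}_0$, by linear maps that are bounded for all $m\ge0$. Localize $f\in H^m_{Q_\pm}$ to charts and iterate. This gives $f=\sum\p^\alpha f_\alpha$ with $f_\alpha\in H^{m+q+1}_{Q_\pm}$. Then $f\mapsto\sum R_\alpha f_\alpha$ is a right inverse of $B$,
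$$
G_\pm:H^m_{Q_\pm}\to H^{m+1}_{Q_\pm},\qquad m\ge0 .
$$
We obtain right inverses $G_\infty$ on $H^m_{Q_\infty}$ and $G$ on $H^m(\Omega)$ in the same way: extend $f$ across $\p\Omega$, work in $\Omega^+\setminus U$ or $\Omega^+$, and restrict. All these operators preserve smoothness and depend continuously on $z$. Put $\Pi=1-GB$.

\smallskip

{\it Step 2: the equation.} Choose a cut-off $\chi_0$ supported in the interior of $Q_+\cup Q_-$ and equal to $1$ near $A\cap\op{supp}\rho$ for all $z$. Since $\rho$ is closed and flat on $\Sigma$,
$$
\rho=\rho_++\rho_-+\rho_\infty,\qquad
\rho_\pm=p(1_{Q_\pm}\chi_0\rho),\qquad\rho_\infty=p((1-\chi_0)\rho),
$$
with smooth closed summands. The last one vanishes near $A$, and we take $U$ so small that it is supported in $Q_\infty$.

Fix an integer $m>n/2+l+1$. Let $\tau_s$ denote translation of sections by $s$ in the $t$-direction. For small $h\in H^{m+k}(\Omega)$ and small $s\ge0$ put $B_\pm=\tau_{\mp s}B_{u+h}\tau_{\pm s}$ and $B_\infty=B_{u+h}$. These operators are close to $B$, so
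$$
\Pi_i=1-G_i(B_iG_i)^{-1}B_i,\qquad i\in\{+,-,\infty\},
$$
is defined and projects $H^m_{Q_i}$ onto the kernel of $B_i$. For $S\in H^m_{Q_\infty}$ set
$$
\mathcal T=\tau_s\Pi_+\rho_++\tau_{-s}\Pi_-\rho_-+\Pi_\infty(\rho_\infty+S),\qquad
\Phi_s(h,S)=\Pi\bigl(E(u+h)-\mathcal T\bigr).
$$
The map $\Phi_s$ takes values in $\mathcal H=\op{Ker}B\subset H^m(\Omega)$, and $\Phi_0(0,0)=0$.

Suppose $\Phi_s(h,S)=0$, and put $e=E(u+h)-\mathcal T$. Then $B_{u+h}e=0$, so $e=GBe=G(B-B_{u+h})e$. For small $h$ this forces $e=0$. If $s>0$, then $\mathcal T$ vanishes on a neighbourhood of $A$ that is independent of $z$. Thus $u+h$ solves the equation there.

The map $\Phi$ is $C^1$ in $(h,S)$, and both $\Phi$ and its differential are norm continuous in $(h,S,s,z)$. Indeed, translations are strongly continuous, and the terms containing them are $C^1$ functions of $h\in H^{m+k-1}$, into which $H^{m+k}$ embeds compactly. By (\ref{BL}), the differential at the origin for $s=0$ is
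$$
\mathcal A(h,S)=Lh+\sum_iG_i\bigl((B'h)\rho_i\bigr)-(1-G_\infty B)S .
$$

\smallskip

{\it Step 3: the range of $\mathcal A$ has finite codimension.} By (E), the operator $P=LL^*+(B^*B)^k$ is elliptic. Let $\chi$ be a cut-off in $\op{int}\Omega$ equal to $1$ near $\overline U$. Given $f\in\mathcal H$, apply a parametrix of $P$ to $\chi f$. This gives $w\in H^{m+2k}$, compactly supported in $\op{int}\Omega$.

The operator $BL$ has order at most $k$ by (\ref{BL}), and $B(\chi f)\in H^m$. Hence
$$
(BB^*)^kBw=BPw-BLL^*w\in H^m ,
$$
so $Bw\in H^{m+2k}$, one derivative better than expected. Therefore $f\mapsto\Pi w-w$ and $f\mapsto LL^*w-\chi f$ are compact maps into $H^{m+2k}$ and $H^m$ respectively. Take $S=(\chi-1)f$. The terms $G_\infty BS$ and $G_i((B'h)\rho_i)$ also gain a derivative. So
$$
f\mapsto\mathcal A(L^*\Pi w,S)
$$
is the identity of $\mathcal H$ plus a compact operator. Thus $\mathcal A$ has closed range of finite codimension, even if $h$ is restricted to the form $L^*\Pi w$.

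\smallskip

{\it Step 4: $\mathcal A$ is onto for small $U$.} The range contains all closed elements of $H^m_{Q_\infty}$, and modulo these it does not depend on the choice of $G_\infty$. So it grows as $U$ shrinks. By Step 3, it suffices to show that a functional $v\in\mathcal H^*$ which annihilates the range for all $U$ is zero. Consider the distribution $\hat v=v\circ p$. It agrees with $v$ on smooth closed sections, and $\hat v\circ p=\hat v$.

Since $p$ is local, $\hat v$ kills the smooth sections supported off $A$. By translation and continuity it kills those supported in $Q_+$ or in $Q_-$. For smooth $h$ we have $\hat v(\mathcal A(h,0))=0$, and each term $G_i((B'h)\rho_i)$ is of one of these kinds. Therefore $\hat v(Lh)=0$.

Let $g$ be smooth and supported near a point of $\op{int}\Sigma$. Lemma \ref{CK}(b) gives $h$ such that $pg-Lh$ is flat on $\Sigma$ and supported in $Q_+\cup Q_-$. This section is a sum of smooth sections supported in $Q_+$ and in $Q_-$. Hence $\hat v(g)=\hat v(pg-Lh)=0$.

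Near any other point of $A$ we have $\rho=0$, so $L^*B^*=0$. Solve the elliptic equation $BB^*Y=B\hat v$ locally, and put $v_1=\hat v-B^*Y$. Then $L^*v_1=0$ and $Bv_1=0$, so $Pv_1=0$ and $v_1$ is smooth. As $p^*B^*=0$, the distribution $\hat v=p^*\hat v=p^*v_1$ is smooth there too. It vanishes off the nowhere dense set $A$, so it vanishes near the point.

Thus $\hat v=0$. Smooth closed sections are dense in $\mathcal H$, because $\Pi$ preserves smoothness. Hence $v=0$.

\smallskip

{\it Step 5: conclusion.} By Steps 3 and 4 there are $U$ and a finite-dimensional space $\mathcal V$ of smooth sections such that $\mathcal A$ is onto when $h$ is restricted to
$$
h=L^*\Pi w+h',\qquad w\in H^{m+2k}(\Omega),\quad h'\in\mathcal V .
$$
This property is open in $z$, and it persists if $U$ is shrunk or $\mathcal V$ enlarged. So one choice serves for all $z$. The spaces $\mathcal H$ form a Hilbert bundle over $Z$, and we take the right inverses of least norm, which are continuous in $z$.

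The implicit function theorem now gives zeros $(w,h',S)$ of $\Phi_s$, continuous in $(s,z)$ and tending to $0$ with $s$. They are zero when $\rho=0$. Fix a small $s>0$ and put $\tilde u=u+h$. Near $A$ the closed section $w_1=\Pi w$ satisfies
$$
E(u+L^*w_1+h')+(B^*B)^kw_1=0 .
$$
This is a determined system of order $2k$ whose linearization is close to $P$, hence elliptic. By interior regularity and Schauder estimates \cite{Mor}, $\tilde u$ is smooth near $A$ and depends continuously on $z$ in $C^\infty$. It is $C^l$-close to $u$ by the Sobolev embedding. If $l$ was taken large enough, it is also generic.
\end{proof}

\section{The h-principle}\label{S4}

We start with a point and then add one simplex at a time.

\begin{lem}\label{pt}
The h-principle holds near a point, and near a smoothly embedded simplex.
\end{lem}

\begin{proof}
Let $\theta_z$ be a family near $x$, holonomic for $z\in\p Z$. By Borel's lemma with parameters, choose sections $u_z$ with $j^\infty_xu_z=\theta_z(x)$ which are the given solutions for $z\in\p Z$. Take a small hypersurface $\Sigma$ through $x$. As $C(u_z)$ is flat at $x$, its product with a standard cut-off of radius $\delta$ tends to $0$ in $C^\infty$ as $\delta\to0$. The Nash--Gromov theorem therefore gives an arbitrarily small change of the Cauchy data after which the constraint holds near $x$.

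Apply Lemma \ref{CK}(a), and then Proposition \ref{real} with $A=\{x\}$ and $\Sigma$ a smaller disc. We get solutions whose jets at $x$ are as close to $\theta_z(x)$ as we wish, up to any fixed order. Nothing has changed for $z\in\p Z$, so Remark \ref{close} proves the first claim.

A simplex can be shrunk within itself, by an ambient isotopy, into any neighbourhood of one of its points. The second claim follows by (N).
\end{proof}

\begin{prop}\label{poly}
The h-principle holds near every finite subcomplex $K\subset\op{int}M$ of dimension at most $n-1$ in a smooth triangulation.
\end{prop}

\begin{proof}
We use induction on $j=\dim K$ and on the number of $j$-simplices. The case $j=0$ is Lemma \ref{pt}. For $j\ge1$ write $K=K_0\cup\Delta$, where $\Delta$ is a $j$-simplex and $K_0\cap\Delta=\p\Delta$. The h-principle holds near $K_0$, $\Delta$ and $\p\Delta$. Let $\theta_z$ be a family near $K$, holonomic for $z\in\p Z$.

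Deform $\theta$, relative to $\p Z$, to solutions $a_z$ near $K_0$, and separately to solutions $b_z$ near $\Delta$. Near $\p\Delta$ the two deformations give a path of formal solutions from $j^\infty a$ to $j^\infty b$. Apply the h-principle near $\p\Delta$ with the parameter ball $Z\times[0,1]$. It deforms this path, with fixed ends, to a path of generic solutions $c_{z,s}$ from $a_z$ to $b_z$. This path is constant in $s$ for $z\in\p Z$.

Inside the common domain of the $c_s$, choose a box
$$
\mathcal C=S^{j-1}\times[0,1]_r\times[-1,1]_y\times[-1,1]^{n-j-1}_{x'} .
$$
We require it to meet $K$ in a collar $\{y=0,\ x'=0\}\subset\op{int}\Delta$ parallel to $\p\Delta$, with $r$ increasing inwards. The coordinate $y$ exists because $j\le n-1$. Define $\theta'$ to be $j^\infty a$ on the outer part of $K$, $j^\infty c_r$ at the points of $\mathcal C$ with coordinate $r$, and $j^\infty b$ on the inner part of $\Delta$. Undoing the deformations above shows that $\theta'$ is homotopic to $\theta$ relative to $\p Z$.

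\smallskip

{\it Interpolation.} For close $s,s'$, use a fixed cut-off in $y$ to form a section equal to $c_s$ for $y\le-\frac14$ and to $c_{s'}$ for $y\ge\frac14$. Consider its constraint on a slice $r=r_0$. It is supported in $|y|\le\frac14$, and it tends to $0$ in $C^\infty$ as $s'-s\to0$, uniformly in $(z,s,r_0)$. Identify the slices by (N), multiply the constraint by a cut-off in $x'$, and remove the product by the Nash--Gromov theorem. Then apply Lemma \ref{CK}(a).

We obtain a section $u^{s,s'}$ near the set $\{r=r_0,\ |x'|_\infty\le\frac12\}$, with $E(u^{s,s'})$ flat on that set. It equals $c_s$ for $y\le-\frac13$ and $c_{s'}$ for $y\ge\frac13$, and it is unchanged for $z\in\p Z$. Its jets along the slice approach those of $c_s$ uniformly as $s'-s\to0$.

\smallskip

{\it The zigzag.} Take a large integer $\nu$, and put $r_i=i/(\nu+1)$ and $s_i=i/\nu$. Choose a smooth embedded arc $\Gamma$ in the $(r,y)$-rectangle, along which $r$ is non-decreasing and which follows the axis $y=0$ near its ends. It should meet each line $r=r_i$, $1\le i\le\nu$, in one segment containing $|y|\le\frac12$, and run through these segments alternately up and down. There is an isotopy $\psi_\lambda$, supported in the interior of $\mathcal C$, such that $\psi_1$ carries $K\cap\mathcal C$ to $S^{j-1}\times\Gamma\times\{0\}$. Put
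$$
A=\psi_1(K),\qquad \Sigma=\bigcup_i\bigl\{r=r_i,\ |y|\le\tfrac25,\ |x'|_\infty\le\tfrac12\bigr\}.
$$

Define a section $u$ near $A\cup\Sigma$ as follows. It equals $a$ before the first vertical segment, $b$ after the last one, and $c_{s_i}$ between the $i$-th segment and the next. Near the $i$-th segment and the $i$-th piece of $\Sigma$ it equals $u^{s_{i-1},s_i}$ if $\Gamma$ goes up there, and $u^{s_i,s_{i-1}}$ if it goes down. These definitions agree on overlaps.

For large $\nu$ the section $u$ is generic, and its jets on $A$ are as close to $\theta'$ as we wish, up to any fixed order. Fix such a $\nu$. Proposition \ref{real} applies and gives solutions $\tilde u$ near $A$, unchanged for $z\in\p Z$. By Remark \ref{close}, $j^\infty\tilde u$ is homotopic to $\theta'$ near $A$.

So near $K$ the holonomic family $j^\infty(\psi_1^*\tilde u)$ is homotopic to $\psi_1^*\theta'$, and through $\psi_\lambda^*\theta'$ to $\theta'$. For $z\in\p Z$ the whole homotopy is holonomic.
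\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\p M\ne\emptyset$, there is a polyhedron $K$ as in Proposition \ref{poly} such that $M$ can be compressed into any neighbourhood of $K$ by an isotopy of embeddings $\iota_\lambda:M\to M$ \cite[4.3.1]{EM}. Let $\theta_z$ be a family on $M$, holonomic for $z\in\p Z$. Deform it near $K$ to a holonomic family. Choose $\iota_\lambda$ so that $\iota_1(M)$ lies in the domain of this deformation.

The homotopy $\iota_\lambda^*\theta$, followed by the pull-back of the deformation under $\iota_1$, ends in a holonomic family on $M$. It stays holonomic on $\p Z$. Thus all relative homotopy sets vanish.
\end{proof}

\section{Einstein metrics}\label{S5}

Let $n\ge4$ and fix a real constant $\lambda$. For Riemannian metrics $g$ put
$$
E(g)=\op{Ric}(g)-\lambda g,\qquad B_gh=\op{div}_g\bigl(h-\tfrac12(\op{Tr}_gh)\,g\bigr).
$$
Condition (E) is the familiar exactness of the Ricci--Bianchi symbol sequence \cite{DT,Ga}. The equation $B_g^*Y=0$ is equivalent to the Killing equation, so (F) holds. Condition (N) is clear. A jet is generic when it admits no formal Killing field. It remains to find the homotopy type of the generic formal solutions.

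A formal Killing field $Y\ne0$ is determined by the non-zero pair $b=Y(0)$, $a=\nabla Y(0)\in\mathfrak{so}(n)$. It preserves all derivatives of the curvature, so for every $d\ge2$
\begin{equation}\label{kill}
\nabla_b\nabla^{d-2}\op{Riem}+a\cdot\nabla^{d-2}\op{Riem}=0
\end{equation}
at the base point. Let $\mathcal B_d\subset\E_{d+1}$ be the set of jets for which (\ref{kill}) has a solution $(b,a)\neq0$. It is closed, invariant under diffeomorphisms, and semi-algebraic in each fibre. All jets over its complement are generic.

Let $\mathfrak g_d$ be the symbol space of order $d$. It consists of the homogeneous polynomial solutions $h$ of degree $d$ of the linearized Ricci-flat equation on Euclidean space. Write $\op{Riem}'(h)$ for the linearized curvature of $h$.

Fix $(b,a)$. If $b\ne0$, then (\ref{kill}) is an affine equation on the fibres of $\E_{d+1}\to\E_d$, with linear part $h\mapsto\p_b\op{Riem}'(h)$. If $b=0$, it is affine on the fibres of $\E_d\to\E_{d-1}$, with linear part $h\mapsto a\cdot\op{Riem}'(h)$. By Lemma \ref{rank} of the Appendix, the ranks of these maps tend to infinity with $d$, uniformly in $(b,a)$. The pairs $(b,a)$ form a space of fixed dimension, so $\op{codim}\mathcal B_d\to\infty$.

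By transversality, any family of formal solutions can therefore be made generic by an arbitrarily small perturbation. By Remark \ref{close}, the members that were generic remain so during this perturbation. Hence the generic formal solutions have the weak homotopy type of all formal solutions. By Proposition \ref{inv} the latter space is weakly contractible, because the space of metrics is convex.

Einstein metrics are analytic in the interior \cite{DK}. So an interior point is generic exactly when no Killing field exists near it \cite{No}. Compressing $M$ into its interior shows that it makes no difference to the weak homotopy type whether genericity is required on $\p M$. Theorem \ref{main} now gives the following.

\begin{theorem}\label{einstein}
Let $M$ be a compact connected manifold of dimension $n\ge4$ with non-empty boundary, and let $\lambda$ be any real number. The space of Riemannian metrics on $M$ which satisfy $\op{Ric}(g)=\lambda g$ and have no local Killing fields is non-empty and weakly contractible.
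\end{theorem}

\begin{rk}
Involutivity alone does not imply the h-principle. The equation $\op{Riem}=0$ is natural and formally integrable, and it has formal solutions on every manifold. But $\C P^2$ with a ball removed carries no flat metric, since it is simply connected and not parallelizable.
\end{rk}

\section{Other field equations}\label{S6}

We list further systems to which Theorem \ref{main} applies. As before, $M$ is compact and connected with $\p M\neq\emptyset$.

\smallskip

{\bf 1. Einstein--Yang--Mills fields.} Let $n\ge4$. The unknowns are a Riemannian metric and a connection, with curvature $F$, on a principal bundle with compact semisimple group. The symbol sequence is the direct sum of the Einstein sequence and copies of the Maxwell sequence, so (E) and (F) hold. The solutions of $B^*Y=0$ are the infinitesimal automorphisms of the pair.

Such an automorphism is determined by $(b,a)$ and the value $\phi$ of its vertical part at one point. If $(b,a)\ne0$, the count of Section \ref{S5} applies unchanged. Otherwise $[\phi,\nabla^{d-1}F]=0$. This is an affine condition on the $d$-th derivatives of the connection. Its rank tends to infinity, as one sees from the plane waves $(\zeta\cdot x)^d\,e\ot\eta$ with $[\phi,\eta]\ne0$ and $\zeta,e$ as in Lemma \ref{rank}. Thus the solutions without formal infinitesimal automorphisms form a non-empty weakly contractible space.

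\smallskip

{\bf 2. Prescribed Ricci curvature.} Let $n\ge3$, and let $\mathcal R$ be a non-degenerate symmetric tensor on an $n$-manifold $X$ without boundary. Consider Riemannian metrics $g$ and immersions $\phi:M\to X$ with
$$
\op{Ric}(g)=\phi^*\mathcal R .
$$
As in \cite{DT,Kr}, we add the consequence that $\phi$ is harmonic as a map to $(X,\mathcal R)$. The identity is $B(e_1,e_2)=B_ge_1+\mathcal R(e_2,d\phi)$, and (E), (F), (N) hold. One component of $B^*Y$ is algebraic and injective in $Y$, so all jets are generic. By Theorem \ref{main} and the h-principle for immersions \cite{EM}, the map $(g,\phi)\mapsto\phi$ is a weak homotopy equivalence from the space of solutions to the space of immersions. This is a global form of DeTurck's theorem.

\smallskip

{\bf 3. Anti-self-dual metrics.} Let $M$ be oriented and $n=4$. The symbol of the equation $W^+(g)=0$ is onto for real $\xi\ne0$ \cite{KK}, so no identity is needed. The space of all anti-self-dual metrics on $M$ is therefore non-empty and weakly contractible.

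\smallskip

{\bf 4. Minimal immersions.} Let $X$ be a Riemannian manifold without boundary, with $\dim X>n$. The mean curvature of an immersion $M\to X$ takes values in the normal bundle. Its symbol is a non-zero multiple of $|\xi|^2$ times the normal projection, so again no identity is needed. Hence the inclusion of the minimal immersions into all immersions $M\to X$ is a weak homotopy equivalence. Unlike in \cite{FL}, no conformal structure is prescribed here, while the dimension and the target are arbitrary.

\section{Conclusion}

Theorem \ref{einstein} settles the homotopy theory of Einstein metrics without local symmetry on manifolds with boundary. Any two such metrics with the same constant are joined by a path of such metrics. Since the space is weakly contractible and the diffeomorphism group acts on it, we also obtain the following.

\begin{theorem}
Let $M$ and $\lambda$ be as in Theorem \ref{einstein}. The homotopy quotient by $\op{Diff}(M)$ of the space of Einstein metrics with constant $\lambda$ and without local Killing fields has the weak homotopy type of $B\op{Diff}(M)$. Every smooth bundle with fibre $M$ over a finite complex carries a continuous fibrewise family of such metrics, unique up to homotopy.
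\end{theorem}

Our method has two limits. It does not reach solutions with symmetries, because there $B$ has no differential right inverse. In particular it misses the Einstein--Maxwell system, where constant gauge transformations always solve $B^*Y=0$. It also uses ellipticity in Proposition \ref{real}, so it does not apply to indefinite metrics.

\appendix
\section{Algebraic verifications}

We first recall a standard property of operators of finite type.

\begin{lem}\label{fin}
Let $P$ be a linear differential operator of order $m$ whose symbol at $x$ is injective for all complex $\xi\ne0$. Then $P$ has no non-zero formal solution at $x$ if and only if the map $j^{q+m}_xY\mapsto j^q_x(PY)$ is injective for all large $q$. This is an open condition on the jet of the coefficients. Near a compact set of such jets one $q$ suffices, and the map has a left inverse depending smoothly on the jet.
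\end{lem}

\begin{proof}
By the Nullstellensatz, the prolonged symbol of $P$ is injective from some order $q_0$ on. This remains true for nearby symbols. So for $q\ge q_0$ the kernel of the map for $q+1$ projects injectively to the kernel for $q$. The images in the kernel for $q_0$ form a decreasing chain of finite-dimensional spaces, whose intersection corresponds to the formal solutions. This proves the equivalence. Injectivity is an open condition, and the pseudo-inverse is a smooth left inverse.
\end{proof}

The next argument is a formal version of Moncrief's description of the cokernel of the constraints \cite{Mo}.

\begin{proof}[Proof of Lemma \ref{kid}]
It suffices to find a differential left inverse of the adjoint of $C'$. Write $C'h=\sum_{i<k}C_i(\p_t^ih|_\Sigma)$, where $C_i$ has order at most $k-i$. We apply Lemma \ref{fin} to the operator $Y\mapsto(j^iC_i^*Y)_{i<k}$ of order $k$.

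Suppose its symbol kills $Y$ at a complex tangential covector $\xi'\ne0$. Put $\xi=\xi'+\mu\,dt$. Then $Y^t\z_B(dt)\z_E(\xi)=0$ for all $\mu\in\C$. By (E) the symbol sequence is exact for large $|\mu|$. So $\z_B(dt)^tY$ lies in the image of $\z_B(\xi)^t$ for large $|\mu|$, and hence for all $\mu$ by (F). Thus
$$
\z_B(dt)^tY=\z_B(\xi'+\mu\,dt)^tY_1(\mu)
$$
with $Y_1$ entire and $Y_1=O(1/\mu)$. By Liouville's theorem $Y_1=0$, and so $Y=0$.

Now let $u$ be a generic formal solution at a point of $\Sigma$, and let $Y$ be a formal series on $\Sigma$ with $C'^*Y=0$. The matrix $\z_B(dt)\z_B(dt)^*$ is invertible. So $Y$ extends to a formal series off $\Sigma$ such that $v=B^*Y$ satisfies $Bv=0$ and $\z_B(dt)v|_\Sigma=0$.

Let $H(t)$ be the Heaviside function and $\delta=H'$. We compute with formal series multiplied by $H$ or by derivatives of $\delta$. We have
$$
B^*(HY)=Hv-\delta\,\z_B(dt)^*Y .
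$$
The operator $L^*$ kills the left side by (\ref{BL}). It kills the last term because $C'^*Y=0$. Hence $L^*(Hv)=0$, and also $B(Hv)=0$ by the choice of the extension.

If $v=t^iv_i+O(t^{i+1})$, the most singular terms of these two equations give $\z_E(dt)^*v_i=0$ and $\z_B(dt)v_i=0$. So $v_i=0$ by (E). Thus $B^*Y=0$, and $Y=0$ by genericity.
\end{proof}

Finally we prove the rank estimate used in Section \ref{S5}.

\begin{lem}\label{rank}
Let $n\ge4$. For every $r$ and all large $d$, the maps $h\mapsto\p_b\op{Riem}'(h)$ and $h\mapsto a\cdot\op{Riem}'(h)$ on $\mathfrak g_d$ have rank at least $r$, for every non-zero vector $b$ and every non-zero $a\in\mathfrak{so}(n)$.
\end{lem}

\begin{proof}
We may complexify. The null cone in $\C^n$ is irreducible and spans $\C^n$. So it lies neither in $b^\perp$ nor in an eigenspace of $a$. Choose pairwise non-proportional null vectors $\zeta_1,\dots,\zeta_r$, with $\zeta_i\cdot b\ne0$ in the first case and $a\zeta_i\notin\C\zeta_i$ in the second. As $n\ge4$, there are vectors $e_i$ such that $\zeta_i,e_i$ span a totally isotropic plane.

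The tensors $h_i=(\zeta_i\cdot x)^d\,e_i\ot e_i$ are harmonic, trace-free and divergence-free, so they lie in $\mathfrak g_d\ot\C$. Their linearized curvatures are non-zero multiples of $(\zeta_i\cdot x)^{d-2}(\zeta_i\wedge e_i)^{\ot2}$. Under either map, the image of $h_i$ has the form $(\zeta_i\cdot x)^{m}\ell_i(x)$. Here $\ell_i\neq0$ is a tensor-valued linear form, and $m\ge d-4$ does not depend on $i$.

Fix $j$, and for $i\ne j$ choose vectors $v_i$ with $\zeta_i\cdot v_i=0$ and $\zeta_j\cdot v_i\ne0$. If $m\ge2r$, the operator $\prod_{i\ne j}\p_{v_i}^2$ kills all these images except the $j$-th. So the images are linearly independent.
\end{proof}

\end{document}
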